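\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}

\title{COUNTING MOD $\ell$ LOCAL SYSTEMS ON A CURVE}
\author{Claude}
\date{Autonomous unpublished manuscript}

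\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a hyperbolic curve over $\overline{\F}_p$. Its tame $\ell$-adic local systems form a union of residue classes in the character variety of a lift of $X$. Drinfeld and Yu counted the points of this set that Frobenius fixes. We count the residue classes themselves. Let $p$ be large and let $Q$ be a prime power prime to $p$, outside a few classes modulo $p^2$. We show that, on every curve, a positive proportion of the $SL_n(\F_Q)$-covers in characteristic zero have good reduction. For affine curves the proportion is asymptotic to an explicit product, whose exponents are the dimensions of the graded pieces of the Hitchin base. For projective curves the same product is an asymptotic lower bound. In particular $SL_n(\F_Q)$ is the Galois group of a tame étale cover of every such curve. The main tool holds for all $p$: for a group with elementary abelian Sylow $p$-subgroups, the number of covers with bad reduction is independent of the curve up to a factor $p/(p-1)$.
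\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $k$ be an algebraic closure of $\F_p$. Let $X$ be a smooth projective connected curve of genus $g$ over $k$, and let $D\subset X$ be a set of $r$ points, with $2g-2+r>0$. Write $\Pi_{g,r}$ for the fundamental group of a Riemann surface of genus $g$ with $r$ punctures. A lift of $(X,D)$ to characteristic zero gives Grothendieck's specialization map
\begin{equation}\label{sp}
\mathrm{sp}:\widehat{\Pi}_{g,r}\longrightarrow \pi_1^t(X-D).
\end{equation}
It is surjective, and it is an isomorphism on the maximal prime-to-$p$ quotients \cite[XIII]{SGA1}. For $\ell\neq p$, the set $E_n$ of irreducible tame $\overline{\mathbb Q}_\ell$-local systems of rank $n$ on $X-D$ is therefore a subset of the character variety of $\Pi_{g,r}$. This subset is a union of residue classes. Indeed, if the reduction modulo $\ell$ of an $\ell$-adic representation factors through \eqref{sp}, then so does the representation, by Grothendieck's theorem for the cover that trivializes the reduction.

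When $D$ is empty, the fixed points of the powers of Frobenius on $E_n$ were counted by Drinfeld \cite{Dr} for $n=2$ and by Yu \cite{Yu} for all $n$. The answer has the shape of a Lefschetz formula, as Deligne had conjectured \cite{De}. Abe and Yu \cite{AY} have since expressed these numbers by an actual Lefschetz formula on a space of isocrystals.

These results leave open how large $E_n$ is, that is, how many representations of $\Pi_{g,r}$ over a finite field $\F_Q$ exist in characteristic $p$. All of them do if $p$ does not divide $|GL_n(\F_Q)|$. Otherwise this is a case of the problem of finding the finite quotients of $\pi_1^t(X-D)$, a group that varies with the curve \cite{Ta}. Raynaud \cite{Ra} and Obus \cite{Ob} gave criteria for good reduction of three-point covers with cyclic Sylow $p$-subgroups. Wewers \cite{We} described the three-point covers with bad reduction when the Sylow subgroup has order $p$. Under the same hypothesis, Bouw and Wewers \cite{BW} and Bouw and Osserman \cite{BO} counted the covers with good reduction in certain families with four branch points. We know of no earlier asymptotic count of this kind on an arbitrary curve. The aim of this article is to give one for the groups $SL_n(\F_Q)$.

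We need some notation. Let $n\geq2$, let $Q$ be a power of a prime $\ell\neq p$, and let $e$ be the order of $Q$ modulo $p$. Thus $p$ divides $|SL_n(\F_Q)|$ exactly when $e\leq n$. We shall assume
\begin{equation}\label{H}
e>n\qquad\text{or}\qquad p^2\nmid Q^e-1 .
\end{equation}
Each class modulo $p$ contains $p$ classes modulo $p^2$, and \eqref{H} excludes at most one of them. Put
\begin{equation}\label{c}
c(g,r)=\prod_{\substack{2\leq d\leq n\\ e\mid d}}\Bigl(1-\frac1d\Bigr)^{(2d-1)(g-1)+dr},
\qquad
\eps=\frac1p+\frac1{\sqrt Q}.
\end{equation}
The exponent is $\dim H^0(X,\omega_X(D)^{\otimes d})$, the dimension of the part of degree $d$ of the Hitchin base. If $e\leq n$, then $Q^n>p$, so $\eps$ tends to $0$ as $p$ grows, uniformly in $Q$.

\begin{thm}\label{main}
Let $G=SL_n(\F_Q)$ and assume \eqref{H}. For any $(X,D)$ as above, put
$$\theta(X,D)=\frac{|\Hom(\pi_1^t(X-D),G)|}{|G|^{2g-1+r}} .$$
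\begin{enumerate}
\item If $r\geq1$, then $\theta(X,D)=c(g,r)+O(\eps)$.
\item If $r=0$, then
$$c(g,0)-O(\eps)\ \leq\ \theta(X,\varnothing)\ \leq\ c(g,0)\prod_{\substack{2\leq d\leq n\\ e\mid d}}\Bigl(1-\frac1d\Bigr)^{2-d}+O(\eps).$$
In particular $\theta(X,\varnothing)=c(g,0)+O(\eps)$ when $n=2$.
\end{enumerate}
The implied constants depend only on $g$, $r$ and $n$.
\end{thm}

In characteristic zero the same ratio is $1+O(1/Q)$. So $\theta(X,D)$ is essentially the proportion of covers that have good reduction. No genericity or ordinarity assumption is made on the curve.

\begin{cor}\label{quot}
There is a constant $p_0(g,r,n)$ with the following property. If $p>p_0(g,r,n)$ and $Q$ satisfies \eqref{H}, then $SL_n(\F_Q)$ is a quotient of $\pi_1^t(X-D)$ for every $(X,D)$ of type $(g,r)$ over $\overline{\F}_p$.
\end{cor}

\begin{ex}
Let $p$ be large and assume \eqref{H}. If $p$ divides $Q^2-1$, then on any projective curve about $2^{-(3g-3)}$ of the $SL_2(\F_Q)$-covers have good reduction. If $p$ divides $Q-1$, then about $3/81$ of the three-point $SL_3(\F_Q)$-covers have ramification indices prime to $p$, and about $2/81$ have good reduction.
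\end{ex}

\begin{rmk}
As $Q$ grows, almost all of the homomorphisms counted are surjective (see \S\ref{sscor}). So $X-D$ carries $(\theta(X,D)+o(1))\,Q^{(n^2-1)(2g-2+r)}$ absolutely irreducible tame $\F_Q$-local systems of rank $n$ with trivial determinant.

Theorem \ref{main} has three limits. It has content only when $p$ is large in terms of $g$, $r$ and $n$. It says nothing about the classes modulo $p^2$ that \eqref{H} excludes. For $r=0$ and $n\geq3$ we expect the lower bound to be the true value, but we do not prove this.
\end{rmk}

\subsection{The approach}

The first step shows that the number of covers hardly depends on the curve. It holds for every $p$.

\begin{thm}[cf.\ Theorem \ref{comp}]\label{compintro}
Let $G$ be a finite group whose Sylow $p$-subgroups are elementary abelian. Let $\beta(X,D)$ be the number of homomorphisms $\Pi_{g,r}\to G$ that do not factor through \eqref{sp}. For any two curves $(X,D)$ and $(X',D')$ of type $(g,r)$ over $k$,
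$$\beta(X,D)\leq\frac{p}{p-1}\,\beta(X',D').$$
\end{thm}

The constant cannot be replaced by anything smaller than $(p+1)/p$. That ratio occurs for $G=\mathbb Z/p$, between a supersingular and an ordinary elliptic curve. Bouw and Wewers \cite{BW} found the same ratio for four-point covers when the Sylow subgroup has order $p$ and a dihedral normalizer. Theirs is the closest earlier result.

The proof makes no use of the stable reduction of the covers. It attaches to a cover $Y$ in characteristic zero a single number, its \emph{depth} $\delta(Y)\geq0$: the largest generic disc on which $Y$ splits has radius $p^{-\delta(Y)}$. Such radii were studied by Dwork and Robba \cite{DR}; see also \cite{Ba}. The depth vanishes exactly when $Y$ has good reduction. For a group as in Theorem \ref{compintro} it is at most $p/(p-1)$. The key point is a lower bound.

\begin{thm}\label{gap}
Let $\fX$ be a smooth projective curve over $W(k)$, let $\fD$ be a finite disjoint union of sections, and let $G$ be any finite group. A $G$-torsor on $(\fX-\fD)_{\Cp}$ has depth $0$ or depth at least $1$.
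\end{thm}

So the sum of the depths of all covers counts the bad ones, up to a factor $p/(p-1)$. This sum obeys a maximum principle in families, and Theorem \ref{compintro} follows. To prove Theorem \ref{gap} we glue local Frobenius pull-backs by Taylor series. This device comes from the theory of isocrystals, and its effect on radii is well known for connections \cite{CD,Ke,AY}. We apply it to covers, of which there are only finitely many.

Theorem \ref{compintro} also holds for stable curves. The second step uses this to compute one proportion on two different degenerations. We add auxiliary branch points whose monodromy is a transvection. The new components then carry hypergeometric local systems, which have good reduction by the work of Katz \cite{Ka}. Comparing the degenerations gives a recursion whose solution is \eqref{c}. The idea of trading one general puncture for a chain of simple ones is borrowed from Gaiotto \cite{Ga}.

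\section{Reduction of the problem}

In this section we extend the counting problem to stable curves and state the comparison theorem in the form that we use.

\subsection{Notation}

Let $W=W(k)$ and let $\Cp$ be the completed algebraic closure of $W[1/p]$. We normalize $|p|=1/p$ and take logarithms to the base $p$. We fix a field isomorphism $\Cp\cong\mathbb C$. Let $G$ be a finite group. An element of $G$ is \emph{$p$-regular} if its order is prime to $p$. Torsors need not be connected.

Let $\gamma_1,\dots,\gamma_r\in\Pi_{g,r}$ be the loops around the punctures. Fix subsets $\mathcal C_1,\dots,\mathcal C_r$ of $G$ that are stable under conjugation and under raising to powers prime to $|G|$. Put
$$\Omega=\{\rho\in\Hom(\Pi_{g,r},G)\mid \rho(\gamma_i)\in\mathcal C_i\text{ for all }i\}.$$
The conditions depend only on the inertia subgroups. So they make sense for the tame fundamental group of a pointed curve over any algebraically closed field.

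\subsection{Good homomorphisms}\label{ssgood}

From now on $X$ is a stable $r$-pointed curve of genus $g$ over $k$, and the marked points are part of the data. Let $X_v$ be the normalizations of its components. Let $D_v\subset X_v$ be the set of points above nodes and marked points. We choose a lift $(\fX_v,\fD_v)$ over $W$ of each $(X_v,D_v)$; everything below holds for any choice. Gluing these lifts gives a stable curve $\fX$ over $W$.

Smooth the nodes of $\fX(\mathbb C)$ and remove the marked points. The result is a surface with fundamental group $\Pi_{g,r}$. The vanishing cycles cut it into pieces with fundamental groups $\Pi_v=\pi_1((\fX_v-\fD_v)(\mathbb C))$.

\begin{defn}
A homomorphism $\Pi_v\to G$ is \emph{good} if it factors through $\pi_1^t(X_v-D_v)$. An element $\rho\in\Omega$ is \emph{good for $X$} if all its restrictions $\rho|_{\Pi_v}$ are good. We write $N(X)$ for the number of such $\rho$, and $\beta(X)=|\Omega|-N(X)$.
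\end{defn}

A good homomorphism sends the loop around each point of $D_v$ to a $p$-regular element. If $X$ is smooth, $N(X)$ is the number of homomorphisms from its tame fundamental group that satisfy the conditions defining $\Omega$. This description defines $N$ for a smooth pointed curve over any algebraically closed field of characteristic $p$.

We use two standard facts.

\begin{lem}\label{std}
\begin{enumerate}
\item Consider a smooth projective curve with disjoint marked sections over a discrete valuation ring of mixed characteristic. A $G$-torsor on the punctured geometric generic fibre comes from the tame fundamental group of the geometric special fibre if and only if it is unramified at the valuation defined by the special fibre.
\item Consider a family of stable pointed curves over a smooth irreducible $k$-curve, with smooth geometric generic fibre $X_{\bar\eta}$. Then $N(X')\leq N(X_{\bar\eta})$ for every closed fibre $X'$.
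\end{enumerate}
\end{lem}

\begin{proof}
The first statement follows from purity of the branch locus and \cite[XIII, \S2]{SGA1}; compare \cite[Proposition 1.1.4]{BW}.

For the second, the admissible fundamental group of $X'$ is the fundamental group of the graph of the groups $\pi_1^t(X'_v-D'_v)$. So $N(X')$ counts homomorphisms from this group. The tame fundamental group of $X_{\bar\eta}$ surjects onto it, compatibly with inertia at the marked points, because tame admissible covers deform. See \cite{Mo,Sa}.
\end{proof}

\subsection{Statement of the comparison theorem}

\begin{thm}\label{comp}
Suppose that the Sylow $p$-subgroups of $G$ are elementary abelian. For any two stable $r$-pointed curves $X$ and $X'$ of genus $g$ over $k$,
$$\beta(X)\leq\frac p{p-1}\,\beta(X').$$
In particular $|N(X)-N(X')|\leq|\Omega|/p$.
\end{thm}

The second assertion follows from the first, which says that $\beta(X)-\beta(X')\leq\beta(X)/p$. The proof is in Section \ref{secomp}.

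\section{The depth of a cover}

In this section we define the depth, bound it from above, and prove Theorem \ref{gap}.

\subsection{Notation}\label{ssdepth}

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$. Let $U$ be a smooth affine curve, or formal curve, over $\cO_C$ with irreducible special fibre. Let $x$ be a coordinate on $U$, that is, an étale map to the affine line. The generic point of the special fibre defines the Gauss absolute value on the fraction field of $\cO(U)$. Let $E$ be the completion.

Put $\partial=d/dx$ and $\partial^{[m]}=\partial^m/m!$. These operators preserve $\cO(U)$, and they have norm at most $1$ on $E$. A $G$-torsor $Y$ over $E$ is the spectrum of a finite étale $E$-algebra $V$. The derivation $\partial$ extends to $V$, and
$$\tau:V\longrightarrow V[[T]],\qquad \tau(f)=\sum_{m\geq0}\partial^{[m]}(f)\,T^m,$$
is a ring homomorphism.

\begin{defn}
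The \emph{depth} $\delta(Y)$ is the smallest $\delta\geq0$ such that all the series $\tau(f)$, for $f\in V$, converge for $|T|<p^{-\delta}$.
\end{defn}

The depth is finite because $\partial$ is a bounded operator on $V$.

Here is the geometric meaning, when $Y$ is a torsor on the generic fibre of $U$. Let $C'$ be a complete algebraically closed extension of $C$. Call a point $\xi\in U(\cO_{C'})$ \emph{generic} if its reduction lies over the generic point of the special fibre. The function $x-x(\xi)$ identifies the residue class of $\xi$ with the open unit disc. For $R\leq1$, let $B(\xi,R)$ be the open subdisc of radius $R$ around $\xi$. The series $\tau(f)$ describe the local sections of $Y$ at $\xi$. Hence
\begin{equation}\label{disc}
Y\text{ is trivial on }B(\xi,R)\iff R\leq p^{-\delta(Y)} .
\end{equation}
Automorphisms of the open unit disc are isometries, so $\delta(Y)$ does not depend on $x$.

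\begin{lem}\label{limit}
Let $y_1,\dots,y_a\in V$, and let $y_1^*,\dots,y_a^*$ be $E$-linear forms on $V$ such that $f=\sum_iy_i^*(f)y_i$ for all $f$. Let $a_m$ be the maximum of $1$ and of the numbers $|y_i^*(\partial^{[j]}y_{i'})|$ with $j\leq m$. Then
$$\delta(Y)=\lim_{\nu\to\infty}p^{-\nu}\log a_{p^\nu}.$$
\end{lem}

\begin{proof}
Give $V$ the norm $\|f\|=\max_i|y_i^*(f)|$. By the Leibniz rule, $\partial^{[j]}$ has operator norm at most $a_m$ for $j\leq m$. It follows that $\delta(Y)=\limsup_m m^{-1}\log a_m$.

Let $P=p^\nu$ and write $m=Pq+j$ with $0\leq j<P$. The numbers $m!$ and $(P!)^q\,q!\,j!$ have the same $p$-adic valuation. So $\partial^{[m]}$ is a unit times $(\partial^{[P]})^q\partial^{[j]}/q!$, and its norm is at most $p^{q/(p-1)}a_P^{q+1}$. Letting $m$ grow gives $\delta(Y)\leq P^{-1}(\log a_P+1/(p-1))$. The lemma follows.
\end{proof}

\subsection{Depth and inertia}

Let $E'$ be one of the fields of which $V$ is the product. It is Galois over $E$; let $I\subset G$ be its inertia group. The value group of $E$ is $|C^\times|$, which is divisible. Hence $I$ is a $p$-group, and $E'$ has the same value group as $E$.

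\begin{prop}\label{inertia}
\begin{enumerate}
\item We have $\delta(Y)=0$ if and only if $I$ is trivial.
\item If $I$ is elementary abelian, then $\delta(Y)\leq p/(p-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E_0\subset E'$ be the fixed field of $I$. The ring $\cO_{E_0}$ is finite étale over $\cO_E$, and $\tau(\cO_E)\subset\cO_E[[T]]$. By the lifting property of étale algebras, $\tau(\cO_{E_0})\subset\cO_{E_0}[[T]]$. So $\delta(Y)=0$ if $I$ is trivial.

Suppose that $I$ is elementary abelian. By Kummer theory, $E'$ is generated over $E_0$ by elements $y$ such that $u=y^p$ is a unit of $\cO_{E_0}$. We have $\tau(y)=y(1+z)^{1/p}$, where $z=\tau(u)/u-1$ lies in $T\cO_{E_0}[[T]]$. The binomial series converges for $|z|<p^{-p/(p-1)}$. This proves (2).

Finally suppose that $\delta(Y)=0$. For $f\in\cO_{E'}$, the series $\tau(f)$ converges on the open unit disc and is integral over $\cO_E[[T]]$. So it is bounded by $1$, and $|\partial f|\leq1$. Scaling by constants gives $|\partial f|\leq|f|$ on $E'$. Thus $\partial$ induces a derivation of the residue field $\widetilde{E}'$, with $\partial x=1$. Now $\widetilde{E}'$ is a function field in one variable over an algebraically closed field. So $x$ is a separating element, and $\widetilde{E}'/\widetilde E$ is separable. By the stability theorem of Grauert and Remmert (\cite[\S5.3.2]{BGR}, \cite[\S6.3]{Te}), finite extensions of $E$ have no defect. Hence $[E':E]=[\widetilde{E}':\widetilde E]$, and $I$ is trivial.
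\end{proof}

By Lemma \ref{std}(1), a homomorphism $\Pi_v\to G$ is therefore good if and only if its torsor has depth $0$.

\subsection{Proof of Theorem \ref{gap}}

Let $\sigma$ be the Frobenius automorphism of $W$, and denote base change along it by a superscript $\sigma$. Let $\fU$ be a non-empty affine open subset of the formal completion of $\fX$, with a coordinate $x$. There is a unique $W$-morphism $\varphi:\fU\to\fU^\sigma$ that lifts the relative Frobenius and satisfies $\varphi^*x^\sigma=x^p$.

\begin{lem}\label{frob}
Let $Y$ be a $G$-torsor on the generic fibre of $\fU^\sigma$ over $\Cp$, with $\delta(Y)<1$. Then $\delta(\varphi^*Y)=\delta(Y)/p$.
\end{lem}

\begin{proof}
Let $\xi$ be a generic point of $\fU$. Then $\varphi(\xi)$ is a generic point of $\fU^\sigma$, and $|x(\xi)|=1$. For $p^{-1/(p-1)}<R\leq1$, the map
$$\varphi:B(\xi,R)\longrightarrow B(\varphi(\xi),R^p)$$
is $x\mapsto x^p$, and it is a connected $\mu_p$-torsor. This applies to $R_0=p^{-\delta(Y)/p}$. By \eqref{disc}, $\varphi^*Y$ is trivial on $B(\xi,R_0)$.

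Suppose that $\varphi^*Y$ is trivial on $B(\xi,R)$, with $R_0<R\leq1$. Then on $B(\varphi(\xi),R^p)$ the torsor $Y$ is induced from the above $\mu_p$-torsor by a homomorphism $\mu_p\to G$. On the smaller disc $B(\varphi(\xi),R_0^p)$, the torsor $Y$ is trivial and the $\mu_p$-torsor is still connected. So the homomorphism is trivial, and $Y$ is trivial on $B(\varphi(\xi),R^p)$. This contradicts \eqref{disc}.
\end{proof}

\begin{lem}\label{glue}
Let $Y$ be as in Lemma \ref{frob}. For any two $W$-morphisms $\varphi,\psi:\fU\to\fU^\sigma$ lifting the relative Frobenius, there is a canonical isomorphism $\varphi^*Y\cong\psi^*Y$. These isomorphisms are compatible with composition and with restriction to open subsets of $\fU$.
\end{lem}

\begin{proof}
Let $y$ be a coordinate on $\fU^\sigma$, let $\partial=d/dy$, and put $u=\varphi^*y-\psi^*y$. Since $\varphi$ and $\psi$ are defined over $W$ and agree modulo $p$, we have $u\in p\cO(\fU)$. Consider the map
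$$\cO(Y)\longrightarrow\cO(\psi^*Y),\qquad f\longmapsto\sum_{m\geq0}\psi^*(\partial^{[m]}f)\,u^m .$$
The supremum norm on the generic fibre of $\fU^\sigma$ is the Gauss norm. So $\|\partial^{[m]}f\|=O(p^{m\delta'})$ for any $\delta'>\delta(Y)$. We can take $\delta'<1$, and therefore the series converges.

The map is a $G$-equivariant ring homomorphism. Its restriction to $\cO(\fU^\sigma)$ is congruent to $\varphi^*$ modulo $p$ and sends $y$ to $\varphi^*y$. As $y$ is étale, this restriction equals $\varphi^*$. We obtain a morphism of torsors $\psi^*Y\to\varphi^*Y$, which must be an isomorphism.

At a generic point $\xi$, this isomorphism is the identification of the fibres of $Y$ at $\psi(\xi)$ and $\varphi(\xi)$ given by the triviality of $Y$ on $B(\psi(\xi),p^{-\delta(Y)})$. A morphism of torsors over a connected base is determined by one fibre. This gives independence of $y$ and both compatibilities.
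\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\Delta$ be the set of depths of $G$-torsors on $(\fX-\fD)_{\Cp}$. It is finite, because the fundamental group is topologically finitely generated. The automorphism $\sigma$ extends to an isometry of $\Cp$, so $\Delta$ is also the set of depths for $(\fX^\sigma-\fD^\sigma)_{\Cp}$. Let $Y$ be a torsor on the latter curve with $0<\delta(Y)<1$. It suffices to show that $\delta(Y)/p\in\Delta$, for then $\Delta\cap(0,1)$ has no smallest element.

Cover the formal completion of $\fX$ by affine open subsets $\fU_i$ with coordinates $x_i$. We arrange that each section in $\fD$ meets only one $\fU_i$, and that in this case $\fD\cap\fU_i$ is defined by $x_i=0$. Let $\varphi_i$ be the lift of Frobenius attached to $x_i$. Then $\varphi_i^{-1}(\fD^\sigma)=\fD\cap\fU_i$ as sets, on the generic fibre as well.

Let $\overline Y$ be the normalization of $\fX^\sigma_{\Cp}$ in $Y$. Each $\varphi_i^*\overline Y$ is finite over the generic fibre of $\fU_i$, and it is a $G$-torsor away from $\fD$. For $i\neq j$ the intersection $\fU_i\cap\fU_j$ does not meet $\fD$. So Lemma \ref{glue} glues these covers to a finite rigid analytic cover of $\fX_{\Cp}$ with an action of $G$. It is algebraic by rigid GAGA. Away from $\fD$ it is a $G$-torsor, and its depth is $\delta(Y)/p$ by Lemma \ref{frob}.
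\end{proof}

\section{Proof of Theorem \ref{comp}}\label{secomp}

We place $X$ and $X'$ in one family. We then compare the sum of the depths at $\fX$ with the same sum at the generic point in characteristic $p$.

\subsection{A family through the two curves}\label{ssfamily}

Let $\mathcal M$ be the scheme of stable $r$-pointed curves of genus $g$ with a projective embedding by the cube of the log canonical sheaf. It is quasi-projective and smooth over $W$. Its special fibre is irreducible, and the smooth curves are dense in it \cite{DM,Kn}. Choose a point $s\in\mathcal M(W)$ representing $\fX$, a $k$-point representing $X'$, and a $k$-point representing a smooth curve.

By Bertini's theorem, general hypersurfaces of large degree through the three resulting $k$-points cut out a smooth irreducible curve in $\mathcal M_k$. Let $X_{\bar\eta}$ be the geometric generic fibre of the universal family over this curve. It is smooth, and Lemma \ref{std}(2) gives
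\begin{equation}\label{semi}
N(X')\leq N(X_{\bar\eta}).
\end{equation}

Lift the equations of the hypersurfaces to $W$ so that they vanish at $s$, and pass to a small affine neighbourhood of $s$. We obtain an integral scheme $S=\Spec A$, smooth of relative dimension one over $W$, with irreducible special fibre. It carries a stable pointed curve $\cX\to S$ with $\cX_s=\fX$.

Choose an affine open subset $U=\Spec B$ of $\cX$ with an étale map $x:U\to\mathbb A^1_S$. We take $U$ disjoint from the marked sections and containing the generic points of all components of $X$. Then $U_s$ is a disjoint union of open subsets $U_v\subset\fX_v$ with non-empty special fibres.

\subsection{The covers in the family}

Identify $\widehat\Pi_{g,r}$ with the fundamental group of the punctured geometric generic fibre of $\cX$, which has characteristic zero. Each $\rho\in\Omega$ gives a torsor $Y_\rho$. All of them are defined over one finite extension $L$ of the fraction field of $A$. Let $A'$ be the integral closure of $A[1/p]$ in $L$, and put $B'=B\otimes_AA'$.

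The scheme $\Spec B'$ is regular of characteristic zero, and on it $Y_\rho$ can ramify only along finitely many fibres over $\Spec A'$. After enlarging $L$, Abhyankar's lemma removes this ramification. By purity, each $Y_\rho$ then extends to a $G$-torsor over $B'$.

Let $M$ be the degree of $L$, and let $C$ be the completed algebraic closure of the fraction field of $A$ for its $p$-adic valuation. We consider two lists of $M$ homomorphisms:
\begin{itemize}
\item the homomorphisms $h:A'\to\Cp$ above $s$, repeated according to their multiplicities in the fibre;
\item the embeddings $w:L\to C$ over $A$.
\end{itemize}
For $b\in B'$, let $|b|_h$ be the maximum over $v$ of the Gauss norms of its specialization along $h$ on the curves $U_v\otimes\cO_{\Cp}$. Let $|b|_w$ be the Gauss norm of its image along $w$ on $U\otimes_A\cO_C$. For a torsor $Y$ over $B'$, define $\delta_h(Y)$ and $\delta_w(Y)$ in the same way, with depths in place of Gauss norms.

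\begin{lem}\label{two}
Suppose that the Sylow $p$-subgroups of $G$ are elementary abelian. For every $h$ and every $w$,
$$\beta(X)\leq\sum_{\rho\in\Omega}\delta_h(Y_\rho),\qquad\qquad \sum_{\rho\in\Omega}\delta_w(Y_\rho)\leq\frac p{p-1}\,\beta(X').$$
\end{lem}

\begin{proof}
View $h$ as a point of the complex curve $\Spec(A'\otimes_W\Cp)$. At a general point near $h$, the fibre of $\cX$ is a smoothing of $\fX(\mathbb C)$, and the monodromies of the $Y_\rho$ run through $\Omega$, up to conjugation. The family is topologically trivial near any compact subset of $U_s(\mathbb C)$. So after reindexing, the specialization of $Y_\rho$ along $h$ is given on $U_v$ by $\rho|_{\Pi_v}$. If $\rho$ is not good for $X$, one of these restrictions has positive depth. By Theorem \ref{gap} that depth is at least $1$. This proves the first inequality.

Along $w$, the $Y_\rho$ are likewise the torsors on the punctured curve $\cX_C$ indexed by $\Omega$. By Lemma \ref{std}(1) and Proposition \ref{inertia}, $N(X_{\bar\eta})$ of them have depth $0$, and the others have depth at most $p/(p-1)$. Now apply \eqref{semi}.
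\end{proof}

\subsection{The maximum principle}

\begin{lem}\label{norm}
For every finite non-empty set $F\subset B'$,
$$\prod_h\ \max_{b\in F}|b|_h\ \leq\ \prod_w\ \max_{b\in F}|b|_w .$$
\end{lem}

\begin{proof}
Let $Z$ be the fibre product over $S$ of one copy of $U$ for each $v$ and of an affine space with coordinates $T_{v,b}$, for $b\in F$. The morphism $Z\to S$ is smooth, and its fibre at the generic point of $S_k$ is geometrically irreducible. So $Z_k$ is integral, and $p$ defines a multiplicative norm $|\cdot|_Z$ on $\cO(Z)[1/p]$. Put
$$\Phi=\sum_{v}\sum_{b\in F}T_{v,b}\,\mathrm{pr}_v^*(b)\ \in\ \cO(Z)\otimes_AA',$$
and let $\Psi\in\cO(Z)[1/p]$ be its norm from $A'$ to $A[1/p]$.

Over $C$ we have $\Psi=\prod_w\Phi_w$. The Gauss norm on $Z\otimes_A\cO_C$ is multiplicative and extends $|\cdot|_Z$. Its value on $\Phi_w$ is $\max_b|b|_w$. So the right side of the inequality equals $|\Psi|_Z$.

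Now restrict $\Psi$ to the component of $Z_s$ on which the $v$-th coordinate lies in $U_v$ for all $v$. Over $\Cp$ this restriction is $\prod_h\Phi_h$, and the Gauss norm of $\Phi_h$ there is $\max_b|b|_h$. So the left side is the Gauss norm of a restriction of $\Psi$. If $\Psi$ lies in $p^a\cO(Z)$, that norm is at most $p^{-a}$. Hence it is at most $|\Psi|_Z$.
\end{proof}

\begin{prop}\label{max}
For every $G$-torsor $Y$ over $B'$, we have $\sum_h\delta_h(Y)\leq\sum_w\delta_w(Y)$.
\end{prop}

\begin{proof}
The $B'$-module $\cO(Y)$ is finite and projective. So there are elements $y_i$ and linear forms $y_i^*$ with $f=\sum_iy_i^*(f)y_i$ for all $f\in\cO(Y)$. The $A'$-linear derivation $\partial=d/dx$ acts on $\cO(Y)$. Let $F_\nu\subset B'$ consist of $1$ and of the elements $y_i^*(\partial^{[j]}y_{i'})$ with $j\leq p^\nu$. By Lemma \ref{limit},
$$\delta_h(Y)=\lim_{\nu\to\infty}p^{-\nu}\log\max_{b\in F_\nu}|b|_h ,$$
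and the same holds with $w$ in place of $h$. Apply Lemma \ref{norm} to $F_\nu$ and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Lemma \ref{two} and Proposition \ref{max} give
$$M\beta(X)\leq\sum_\rho\sum_h\delta_h(Y_\rho)\leq\sum_\rho\sum_w\delta_w(Y_\rho)\leq M\,\frac p{p-1}\,\beta(X').\qedhere$$
\end{proof}

\section{Some results on transvections}

This section does not depend on Sections 3 and 4. From now on $G=SL_n(\F_Q)$ and $p>n$. Implied constants depend only on $n$ and on the topological types involved. Two probability distributions are called \emph{close} if their distance in total variation is $O(1/Q)$.

A \emph{transvection} is a matrix $1+v\otimes\lambda$, where $v$ is a non-zero vector, $\lambda$ is a non-zero linear form, and $\lambda(v)=0$. Transvections have order $\ell$. They form a set that is stable under conjugation and under powers prime to $\ell$.

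\subsection{Hypergeometric triples}

\begin{lem}\label{hyper}
Let $m\geq2$, let $a\in SL_m(\F_Q)$, let $t$ be a transvection, and put $b=at$. Suppose that the characteristic polynomials of $a$ and $b$ are coprime. The representation of $\Pi_{0,3}$ with local monodromies $(a,t,b^{-1})$ is good if and only if $a$ and $b$ are $p$-regular.
\end{lem}

\begin{proof}
The condition is clearly necessary. Conversely, lift the eigenvalues of $a$ and $b$ to roots of unity in $\overline{\mathbb Q}_\ell$ of order prime to $\ell p$. The two lists are disjoint. By \cite[Theorem 8.4.2]{Ka}, there is a tame hypergeometric local system of rank $m$ on $\mathbb P^1_k-\{0,1,\infty\}$ with the following local monodromies. At $0$ the eigenvalues are the first list, at $\infty$ they are the inverses of the second list, and at $1$ the monodromy is a pseudo-reflection. Reduce a stable lattice. We get a good representation $(a',t',b'^{-1})$ over $\overline\F_\ell$, in which $a'$ and $b'$ have the same characteristic polynomials as $a$ and $b$, and $a'-b'$ has rank one.

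It remains to see that the pairs $(a,b)$ and $(a',b')$ are conjugate over $\overline\F_\ell$, for then the two representations have the same kernel. This is Levelt's theorem (see \cite[Theorem 3.5]{BH}), whose proof works over any field. Let $H$ be the hyperplane $\ker(a-b)$. Choose $v\neq0$ such that $v,av,\dots,a^{m-2}v$ lie in $H$. Then $a^jv=b^jv$ for $j\leq m-1$. If these $m$ vectors were dependent, $H$ would contain a non-zero $a$-stable subspace, and $a$ and $b$ would share an eigenvalue. So they form a basis, in which $a$ and $b$ are the companion matrices of their characteristic polynomials. The same applies to $(a',b')$.
\end{proof}

\subsection{Characteristic polynomials}

For $2\leq m\leq n$, let $\cP_m$ be the set of monic polynomials of degree $m$ over $\F_Q$ with constant term $(-1)^m$. It has $Q^{m-1}$ elements. A uniform element of $\cP_m$ is separable with probability $1-O(1/Q)$. With the same probability it is coprime to any given polynomial of degree $m$.

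Whether a matrix is $p$-regular depends only on its characteristic polynomial: all the roots must have order prime to $p$. Let $u_m$ be the proportion of elements of $\cP_m$ with this property.

For a partition $\mu$ of $m$, let $T_\mu$ be the group of elements of norm one in $\prod_i\F_{Q^{\mu_i}}$. Its order is
\begin{equation}\label{torus}
|T_\mu|=\frac{\prod_i(Q^{\mu_i}-1)}{Q-1}=Q^{m-1}\bigl(1+O(1/Q)\bigr).
\end{equation}
Let $f\in\cP_m$ be separable, with irreducible factors of degrees $\mu_i$. The matrices with characteristic polynomial $f$ form a single conjugacy class of $SL_m(\F_Q)$, with centralizer $T_\mu$. Therefore a conjugation-invariant distribution on $G$ is close to uniform if and only if the distribution of its characteristic polynomial is close to uniform.

\begin{lem}\label{um}
We have
$$u_m=\prod_{\substack{2\leq d\leq m\\ e\mid d}}\Bigl(1-\frac1d\Bigr)+O\Bigl(\frac1p+\frac1Q\Bigr).$$
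\end{lem}

\begin{proof}
Let $z_\mu$ be the order of the centralizer of a permutation of cycle type $\mu$. Each separable polynomial of type $\mu$ comes from $z_\mu$ elements of $T_\mu$. The inseparable polynomials account for $O(Q^{m-2})$ elements of $T_\mu$. Hence
$$u_m=\sum_\mu\frac1{z_\mu\,|T_\mu|_p}+O(1/Q),$$
where $|T_\mu|_p$ is the $p$-part of $|T_\mu|$. Up to $O(1/p)$, the sum is the proportion of permutations of $m$ letters whose type $\mu$ satisfies $p\nmid|T_\mu|$.

We now use \eqref{torus}. If $e=1$, these permutations are the $m$-cycles, because $p>m$. Their proportion is $1/m=\prod_{d=2}^m(1-1/d)$. If $e>1$, they are the permutations with no cycle of length divisible by $e$. Their proportion is the coefficient of $x^m$ in $(1-x^e)^{1/e}/(1-x)$, which is $\prod_{1\leq j\leq m/e}(1-1/(je))$.
\end{proof}

\subsection{Random products of transvections}

\begin{lem}\label{onestep}
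Let $a\in SL_m(\F_Q)$ and let $v$ be a cyclic vector for $a$. Let $\lambda$ be uniform among the linear forms vanishing on $v$. Then the characteristic polynomial of $a(1+v\otimes\lambda)$ is uniform on $\cP_m$.
\end{lem}

\begin{proof}
Let $f$ be the characteristic polynomial of $a$. That of $a(1+v\otimes\lambda)$ is $f-f_\lambda$, where
$$f_\lambda(x)=f(x)\,\lambda\bigl((x-a)^{-1}av\bigr).$$
If $f_\lambda=0$, then $\lambda(a^jv)=0$ for all $j\geq1$, so $\lambda=0$. Thus $\lambda\mapsto f_\lambda$ is a linear bijection from all linear forms to the polynomials of degree less than $m$. Finally $f_\lambda(0)=-f(0)\lambda(v)$.
\end{proof}

\begin{prop}\label{walk}
Let $t_1,t_2,\dots$ be independent uniform transvections in $G$.
\begin{enumerate}
\item Let $a\in G$ have separable characteristic polynomial, and let $\nu\leq n$. The characteristic polynomials of $at_1,\ at_1t_2,\ \dots,\ at_1\cdots t_\nu$ are jointly close to uniform on $\cP_n^{\,\nu}$.
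\item Put $b_m=t_1\cdots t_m$. With probability $1-O(1/Q)$, for each $2\leq m\leq n$ there is a decomposition $\F_Q^n=V_m\oplus K_m$ with $\dim V_m=m$, such that $t_1,\dots,t_m$ preserve $V_m$ and fix $K_m$ pointwise. Let $f_m$ be the characteristic polynomial of $b_m$ on $V_m$, and put $f_1=x-1$. Then $b_{m-1}$ has characteristic polynomial $(x-1)f_{m-1}$ on $V_m$. Moreover $(f_2,\dots,f_{n-1},b_n)$ is close to uniform on $\cP_2\times\dots\times\cP_{n-1}\times G$.
\end{enumerate}
\end{prop}

\begin{proof}
At a cost of $O(1/Q)$, we may take $t_i=1+v_i\otimes\lambda_i$ with $v_i$ a uniform vector and $\lambda_i$ uniform among the forms vanishing on $v_i$. For a matrix with separable characteristic polynomial, the non-cyclic vectors lie in at most $n$ proper subspaces. So (1) follows from Lemma \ref{onestep} by induction on $\nu$.

For (2), let $V_m$ be the span of $v_1,\dots,v_m$, and let $K_m$ be the common kernel of $\lambda_1,\dots,\lambda_m$. The $t_i$ with $i\leq m$ preserve $V_m$ and fix $K_m$. We argue by induction on $m$, discarding events of probability $O(1/Q)$.

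We claim that $\dim V_m=m$ and that $v_m$ is a cyclic vector for $b_{m-1}$ on $V_m$. For $m=2$ this holds as soon as $\lambda_1(v_2)\neq0$. For $m\geq3$, write $v_m=v'+v''$ in $V_{m-1}\oplus K_{m-1}$. We may assume that $f_{m-1}$ is separable with $f_{m-1}(1)\neq0$, that $v'$ is cyclic in $V_{m-1}$, and that $v''\neq0$. The claim follows. In both cases $b_{m-1}$ has characteristic polynomial $(x-1)f_{m-1}$ on $V_m$.

By Lemma \ref{onestep} applied in $V_m$, the polynomial $f_m$ is uniform, conditionally on all earlier choices. We may assume that $f_m(1)\neq0$, so that $V_m\cap K_m=0$. Since $\dim K_m\geq n-m$, this gives the decomposition.

So $(f_2,\dots,f_n)$ is close to uniform. Conditionally on $(f_2,\dots,f_n)$, the distribution of $b_n$ is invariant under conjugation by $G$. This gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Notation}

We write $a\approx b$ for $a-b=O(\eps)$. The theorem is trivial unless $\eps$ is small. So we may assume that $p>n$ and that every $u_m$ is at least $1/(2n)$. The Sylow $p$-subgroup of $GL_n(\F_Q)$ is then a product of $\lfloor n/e\rfloor$ cyclic groups, each of order the $p$-part of $Q^e-1$. By \eqref{H}, Theorem \ref{comp} applies to $G$.

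Let $r\geq1$. Consider stable curves of genus $g$ with $r+\nu$ marked points. At $r$ of them, the \emph{free points}, take $\mathcal C_i=G$. At the other $\nu$, the \emph{transvection points}, let $\mathcal C_i$ be the set of transvections. Let $\theta(g,r,\nu)$ be the ratio $N(X)/|\Omega|$ for one such curve $X$. By Theorem \ref{comp}, any other choice of $X$ changes it by at most $1/p$. We put $\theta(g,r)=\theta(g,r,0)$, and by convention $\theta(0,2)=u_n$.

The group $\Pi_{g,r+\nu}$ is free on the standard generators other than the loop around one free point. So a uniform element of $\Omega$ consists of $2g+r-1$ uniform elements of $G$ and $\nu$ uniform transvections $t_1,\dots,t_\nu$, all independent.

\subsection{Three degenerations}

\begin{prop}\label{rec}
\begin{enumerate}
\item If $r\geq2$, or if $r=1$ and $g\geq1$, then $\theta(g,r,\nu)\approx u_n^\nu\,\theta(g,r)$ for $1\leq\nu\leq n$.
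\item If $r\geq2$, then $\theta(0,r,n)\approx u_2\cdots u_{n-1}\,\theta(0,r+1)$.
\item If $g\geq1$ and $r\geq1$, then $\theta(g,r,1)\approx\theta(g-1,r+2)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a smooth main component of type $(g,r)$. At its last point attach a chain of $\nu$ lines. Each line carries one transvection point, and the last one also carries a free point. An element of $\Omega$ consists of its restriction to the main component and of the transvections $t_1,\dots,t_\nu$. Let $a$ be the monodromy at the attaching point. With suitable orientations, the $j$-th line carries the triple
$$\bigl(at_1\cdots t_{j-1},\ t_j,\ (at_1\cdots t_j)^{-1}\bigr).$$

The characteristic polynomial of $a$ is separable with probability $1-O(1/Q)$. This is clear if $r\geq2$, since $a$ is then uniform. If $r=1$, then $a$ is a product of $g$ commutators. The discriminant of its characteristic polynomial is a function of bounded degree on the irreducible variety $SL_n^{2g}$. It is not zero, because over $\overline\F_\ell$ every diagonal matrix of determinant one is the commutator of a diagonal matrix and a lift of an $n$-cycle. So it vanishes at a proportion $O(1/Q)$ of the rational points.

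Suppose that the restriction to the main component is good. Then $a$ is $p$-regular. By Proposition \ref{walk}(1) and Lemma \ref{hyper}, the chain is good with probability $u_n^\nu+O(1/Q)$ whenever $a$ has separable characteristic polynomial. This proves (1) when the type $(g,r)$ is stable. For $(g,r)=(0,2)$ we use the chain alone. Then $a$ is uniform, and it is $p$-regular with probability $u_n+O(1/Q)$.

(2) Take a main component of type $(0,r+1)$. At its last point attach a chain of $n-1$ lines carrying the $n$ transvection points, with two of them on the line farthest from the main component. In the notation of Proposition \ref{walk}(2), the lines carry the triples $(b_{m-1},t_m,b_m^{-1})$ for $2\leq m\leq n$. The restriction to the main component is given by $b_n$ and $r-1$ further independent uniform elements of $G$.

With probability $1-O(1/Q)$, the $m$-th triple is the sum of a trivial representation and a representation on $V_m$ to which Lemma \ref{hyper} applies. The chain is then good if and only if $b_2,\dots,b_n$ are $p$-regular. The condition on $b_n$ is automatic when the main component is good. The others depend only on $f_2,\dots,f_{n-1}$. So (2) follows from the last assertion of Proposition \ref{walk}(2).

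(3) Take a smooth main component of type $(g-1,r+2)$. Join its last two points by a line carrying the transvection point. The restriction to the main component is given by the monodromies $a$ and $a'$ at the two nodes and by $2g+r-3$ further elements of $G$. An element of $\Omega$ is given by these further elements, by $a$, by the transvection $t$, and by the monodromy $b$ along a loop passing through both nodes. The line carries the triple $(a,t,(at)^{-1})$, and $a'=b(at)^{-1}b^{-1}$.

By Proposition \ref{walk}(1), the pair $(a,a')$ is close to uniform on $G\times G$. So the main component is good with probability $\approx\theta(g-1,r+2)$. In that case $a$ and $at$ are $p$-regular. By Lemma \ref{hyper} the line is then good as well, outside an event of probability $O(1/Q)$.
\end{proof}

\subsection{Proof of the first part}

Put $\kappa=u_n^n/(u_2\cdots u_{n-1})$. Parts (1) and (2) of Proposition \ref{rec} give $\theta(0,r+1)\approx\kappa\,\theta(0,r)$ for $r\geq2$. Hence $\theta(0,r)\approx u_n\kappa^{r-2}$. Parts (1) and (3) give $\theta(g,r)\approx u_n^{-1}\theta(g-1,r+2)$. Therefore
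$$\theta(g,r)\approx u_n^{1-g}\,\kappa^{2g-2+r}\qquad(r\geq1).$$
Substitute Lemma \ref{um}. If $e\mid d$, the factor $1-1/d$ occurs in $u_n$ with exponent $1$, and in $\kappa$ with exponent $n-(n-d)=d$. So its exponent in $\theta(g,r)$ is
$$1-g+d(2g-2+r)=(2d-1)(g-1)+dr .$$
Thus $\theta(g,r)\approx c(g,r)$. \qed

\subsection{Proof of the second part}

Let $r=0$ and $g\geq2$. Put $\zeta=\sum_\chi\chi(1)^{-2}$, the sum being over the irreducible characters of $G$. The group $G$ has $O(Q^{n-1})$ conjugacy classes. For large $Q$, its non-trivial irreducible characters have degree at least $(Q^{n-1}-1)/2$, by \cite{LaS}. So $\zeta=1+O(1/Q)$. By Frobenius's formula,
\begin{equation}\label{total}
|\Hom(\Pi_{g,0},G)|=|G|^{2g-1}\sum_\chi\chi(1)^{2-2g}=|G|^{2g-1}\bigl(1+O(1/Q)\bigr).
\end{equation}
By Theorem \ref{comp}, it suffices to prove each of the two bounds for $N(X)/|G|^{2g-1}$ on one stable curve $X$.

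Let $X$ have two smooth components that meet at $m$ nodes. For an $m$-tuple $\bC$ of conjugacy classes, let $z(\bC)$ be the product of the orders of their centralizers. Let $n_i(\bC)$ be the number of good homomorphisms on the $i$-th component with local monodromies in $\bC$. A homomorphism on $\Pi_{g,0}$ consists of its two restrictions and of $m$ elements conjugating the local monodromies on one side to the inverses of those on the other, the first element being $1$. Hence
\begin{equation}\label{vk}
N(X)=\frac1{|G|}\sum_{\bC}n_1(\bC)\,n_2(\bC^{-1})\,z(\bC).
\end{equation}

\subsubsection*{The lower bound}

Glue two copies of the same line with $g+1$ marked points, using the same lift for both. Then $n_1=n_2$. Let $\Sigma$ be the set of tuples of $p$-regular classes with separable characteristic polynomials. The automorphism $a\mapsto{}^ta^{-1}$ of $G$ preserves goodness, and it sends each such class to its inverse. So $n_2(\bC^{-1})=n_1(\bC)$ for $\bC\in\Sigma$. By \eqref{vk} and the Cauchy--Schwarz inequality,
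$$N(X)\geq\frac1{|G|}\sum_{\bC\in\Sigma}n_1(\bC)^2z(\bC)\geq\frac1{|G|}\,\frac{\bigl(\sum_{\bC\in\Sigma}n_1(\bC)\bigr)^2}{\sum_{\bC\in\Sigma}z(\bC)^{-1}} .$$
The sum in the numerator is $|G|^g(\theta(0,g+1)+O(\eps))$. The denominator is $u_n^{g+1}+O(1/Q)$. Since $\theta(0,g+1)\approx u_n\kappa^{g-1}$, we obtain
$$\frac{N(X)}{|G|^{2g-1}}\geq u_n^{1-g}\kappa^{2g-2}-O(\eps)=c(g,0)-O(\eps).$$

\subsubsection*{The upper bound}

Glue a component of type $(g-2,3)$ to a line at three points. For a triple $\bC=(C_1,C_2,C_3)$ of classes and an integer $j\geq0$, put
$$w_j(\bC)=\sum_\chi\frac{\chi(C_1)\chi(C_2)\chi(C_3)}{\chi(1)^{2j+1}} .$$
By Frobenius's formula, $\Pi_{j,3}$ has $|G|^{2j+2}w_j(\bC)/z(\bC)$ homomorphisms with local monodromies in $\bC$. In particular $w_j$ is real and non-negative, and $w_j(\bC^{-1})=w_j(\bC)$. In \eqref{vk}, bound $n_2$ by the number of all homomorphisms on the line. This gives
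$$\frac{N(X)}{|G|^{2g-1}}\leq\sum_{\bC}\frac{n_1(\bC)}{|G|^{2g-2}}\,w_0(\bC)\leq\theta(g-2,3)+O(\eps)+\sum_{\bC}\frac{w_{g-2}(\bC)\,|w_0(\bC)-1|}{z(\bC)} .$$
The functions $\chi\otimes\chi\otimes\chi$ are orthonormal for the weights $z(\bC)^{-1}$. So by the Cauchy--Schwarz inequality, the last sum is at most $\zeta^{1/2}(\zeta-1)^{1/2}=O(Q^{-1/2})$.

Finally $\theta(g-2,3)\approx c(g-2,3)$ by the first part. In this product the exponent of $1-1/d$ is $(2d-1)(g-1)+2-d$. This is the stated bound. \qed

\subsection{Proof of Corollary \ref{quot}}\label{sscor}

Suppose first that $e>n$, so that $|G|$ is prime to $p$. The group $G$ is generated by two elements, and $\Pi_{g,r}$ surjects onto a free group of rank two. So $G$ is a quotient of $\pi_1^t(X-D)$ by Grothendieck's theorem.

Suppose now that $e\leq n$. Then $Q>p^{1/n}$, so $Q$ is large and $\eps$ is small when $p$ is large. The number $c(g,r)$ is at least the product \eqref{c} taken over all $2\leq d\leq n$. Call this product $c_0$; it is positive and depends only on $g$, $r$ and $n$. By Theorem \ref{main}, for large $p$ there are at least $\frac12c_0|G|^{2g-1+r}$ good homomorphisms.

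It remains to see that only $o(|G|^{2g-1+r})$ homomorphisms $\Pi_{g,r}\to G$ fail to be surjective as $Q\to\infty$. The proportion of homomorphisms $\Pi_{g,r}\to PSL_n(\F_Q)$ that are surjective tends to $1$. This is due to Kantor and Lubotzky \cite{KL} when $r\geq1$, and to Liebeck and Shalev \cite{LiS} when $r=0$. There are $O(|G|^{2g-1+r})$ such homomorphisms, as in \eqref{total}, and each has at most $n^{2g+r}$ lifts to $G$. Since $G$ is perfect, every lift of a surjection is a surjection. So some good homomorphism is surjective. \qed

\end{document}
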